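\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\rmh}{\mathrm{h}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\bG}{\mathbf{G}}

\begin{document}

\title{Linear forms in logarithms of numbers close to $1$\\ at different scales:\\ binomial forms and Pillai's equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove effective lower bounds for linear forms in logarithms in which each logarithmic height is divided by a parameter of its own, measuring how close that particular number is to $1$. For rational numbers close to a finitely generated group, the product of the logarithmic heights is thereby replaced by their maximum. This is the Lang--Waldschmidt conjecture for such numbers, up to the value of the exponent.

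We deduce lower bounds for binomial forms $ax^d+by^d$ with $|a/b|$ close to such a group, and we count the integers represented by families of these forms with no condition on the size of the coefficients. We also prove Pillai's conjecture on $x^p-y^q=k$, effectively, for $x$ close to such a group and $y$, $p$, $q$ arbitrary. The set of admissible $x$ may have $X^{1-\delta}$ elements up to $X$.
\end{abstract}

\section{Introduction}\label{S:intro}

In order to count the integers represented by a family of forms $aX^d+bY^d$, Fouvry and Waldschmidt \cite[Corollary 5.2]{FW} use the inequality
\begin{equation}\label{E:FW}
|ax^d+by^d|\ge \max\{|ax^d|,|by^d|\}\exp\{-C(\log d)(\log X)(\log \mathcal A)\}.
\end{equation}
Here $X=\max\{|x|,|y|\}$ and $\mathcal A=\max\{|a|,|b|\}$ are at least $2$, and the left side is not zero. The product $(\log X)(\log\mathcal A)$ is what limits the size of the coefficients in their theorem. According to the conjecture of Lang and Waldschmidt (\cite[p.~212]{La}, \cite[Conjecture 7.1]{FW}), the product of the three logarithms can be replaced by their sum. In \cite[\S7]{FW} this conjecture is assumed with an unspecified exponent, and even this weak form implies Pillai's conjecture. We prove the weak form, for each fixed number of logarithms, on a large class of numbers.

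We write $\rmh$ for the absolute logarithmic Weil height and $\rmH=\rme^{\rmh}$. Let $\lambda_1,\dots,\lambda_n$ be complex numbers such that the $\alpha_j=\rme^{\lambda_j}$ lie in a number field of degree $D$. Let $A_j$ and $E_j$ be real numbers with
\begin{equation}\label{E:hyp}
\rme\le E_j\le A_j,\qquad \rmh(\alpha_j)\le\log A_j,\qquad E_j|\lambda_j|\le \rme\log A_j\qquad(1\le j\le n).
\end{equation}
Finally let $b_1,\dots,b_n$ be rational integers such that
$$
\Lambda=b_1\lambda_1+\cdots+b_n\lambda_n\ne0 .
$$
No independence is required of the $\alpha_j$. The paper rests on two estimates.

\begin{theorem}[Arbitrary coefficients]\label{Th:I}
Let $B\ge\max_j\max\{|b_j|,E_j\}$ and
$$
\Omega=\prod_{j=1}^n\frac{\log A_j}{\log E_j}\cdot
$$
Then
$$
\log|\Lambda|\ge -C\,\Omega\,(\log 3\Omega)^{3n^2}\log B,
$$
where $C$ is effectively computable in terms of $n$ and $D$.
\end{theorem}

The next bound is linear in the height of one distinguished number, which need not be close to $1$.

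\begin{theorem}[One arbitrary number]\label{Th:II}
Put $d=|b_n|$. Assume that $|b_j|\le d$ and $A_j\le A_n$ for all $j$, and let
$$
\Omega'=\prod_{j=1}^{n-1}\frac{\log A_j}{\log E_j}\cdot
$$
Then
$$
\log|\Lambda|\ge -C\,\Omega'\,(\log 3d)^{3n^2}\log A_n,
$$
where $C$ is effectively computable in terms of $n$ and $D$.
\end{theorem}

The estimates of Baker and W\"ustholz \cite{BW} and of Matveev \cite{Ma} correspond to $E_j=\rme$. Shorey \cite{Sh} discovered that one gains when \emph{all} the $\alpha_j$ are close to $1$. The general form of this gain \cite[Theorem 9.1]{W2} corresponds to $E_1=\dots=E_n$; see \cite{Bu1,Bu2} for applications. In these cases the known bounds are sharper than Theorem \ref{Th:I}, since they do not contain the power of $\log3\Omega$. However, a common parameter is limited by the worst of the $\alpha_j$. The presence of $\log 2$ in $\Lambda$ is enough to cancel the gain, whereas in Theorems \ref{Th:I} and \ref{Th:II} it only multiplies $\Omega$ or $\Omega'$ by a constant.

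For the applications we fix a finitely generated multiplicative group $\Gamma$ of positive real algebraic numbers and a real number $\delta$ with $0<\delta\le1/2$. We put $\kappa=6(2+\operatorname{rank}\Gamma)^2$.

\begin{definition}\label{D:close}
We denote by $\calN=\calN(\Gamma,\delta)$ the set of positive rational numbers $r$ for which there is $\gamma\in\Gamma$ with
$$
|\log(r/\gamma)|\le\delta^{-1}\rmH(r)^{-\delta}\quad\hbox{and}\quad \rmh(\gamma)\le\delta^{-1}(1+\rmh(r)).
$$
Such a $\gamma$ is called an \emph{approximant} of $r$.
\end{definition}

\begin{example}\label{Ex}
For $\Gamma=2^{\Z}$, the set $\calN$ contains the integers of all the intervals $[2^i,2^i+2^{(1-\delta)i}]$, hence $\gg X^{1-\delta}$ integers up to $X$. Each of the following sets is also contained in $\calN$, for suitable $\Gamma$ and $\delta$:
\begin{itemize}
\item the numbers $1+1/x$ for integers $x\ge1$, together with any finite set of positive rationals;
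\item the nonzero values $|f(t)/g(t)|$ for $t\in\Z$, where $f,g\in\Z[t]$ have the same degree;
\item the positive terms of a linear recurrence sequence of integers with a simple dominant root $>1$, such as the Fibonacci sequence.
\end{itemize}
\end{example}

In the next three statements, $C$ is effectively computable in terms of $\Gamma$ and $\delta$, and also of $n$ in the first one.

\begin{theorem}[Weak Lang--Waldschmidt conjecture on $\calN$]\label{Th:LW}
Let $a_1,\dots,a_n$ be elements of $\calN$ with $\rmH(a_j)\le A$, and let $b_1,\dots,b_n$ be integers with $|b_j|\le B$. If $a_1^{b_1}\cdots a_n^{b_n}\ne1$, then
$$
|b_1\log a_1+\cdots+b_n\log a_n|\ge(2AB)^{-C}.
$$
\end{theorem}

For instance, the effective irrationality exponent of $\log(1+1/x)/\log(1+1/y)$ is bounded by an absolute constant for all positive integers $x\ne y$. When $y=1$, the estimates quoted above give $O(\log x)$. For \emph{fixed} rational $a_j$, Chudnovsky \cite{Ch} has recently obtained an exponent of $B$ which depends only on $n$. His constant is ineffective, and its dependence on the $a_j$ is unknown.

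\begin{theorem}[Binomial forms]\label{Th:binomial}
Let $a,b,x,y$ be nonzero integers with $\max\{|x|,|y|\}\ge2$, and let $d\ge2$. Assume that $|a/b|$ lies in $\calN$, with approximant $\gamma$. If $ax^d+by^d\ne0$ and $\gamma|x/y|^d\ne1$, then
$$
|ax^d+by^d|\ge\max\{|ax^d|,|by^d|\}^{\,1-C(\log d)^\kappa/d}.
$$
\end{theorem}

Unlike \eqref{E:FW}, this remains nontrivial however large $\mathcal A$ is. The hypothesis $\gamma|x/y|^d\ne1$ is needed: the form $X^d+(d-2^d)Y^d$ of \cite[\S4]{FW} takes the value $d$ at $(2,1)$. As an example, let $f,g\in\Z[t]$ have the same degree. In any solution of
$$
f(t)x^d-g(t)y^d=m,\qquad mf(t)g(t)\ne0,\quad\max\{|x|,|y|\}\ge2,
$$
we have $d\ll_{f,g}\log 2|m|$, uniformly in $t$. The consequence for the counting problem of \cite{FW} is Corollary \ref{Cor:count}.

\begin{theorem}[Pillai's equation]\label{Th:Pillai}
Let $x,y,p,q$ denote integers $\ge2$ with $x\in\calN$.
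\\
(a) If $x^p\ne y^q$, then
$$
|x^p-y^q|\ge\max\{x^p,y^q\}^{\,1-C/p-C(\log q)^\kappa/q}.
$$
(b) For every integer $k\ne0$, the equation $x^p-y^q=k$ has only finitely many such solutions $(x,y,p,q)$, and they are effectively bounded.
\end{theorem}

The conjectured exponent in (a) is $1-1/p-1/q-\epsilon$. For general $k$, finiteness was known when one of the four unknowns is fixed, and when $x$ is composed of fixed primes; see \cite[Chapter 12]{ST} and \cite{W3}. The latter condition allows only a power of $\log X$ values of $x$ up to $X$.

Theorems \ref{Th:I} and \ref{Th:II} are proved together in \S\ref{S:proof}. We use Laurent's interpolation determinants \cite{Lau} with Fel'dman's binomial polynomials, in the setting of Schneider's method in several variables \cite{W2}. For Theorem \ref{Th:I} we also differentiate in one direction, as in Waldschmidt's dual \cite{W1} of the method of Hirata-Kohno \cite{HK}. The choice of an extremal subspace, which disposes of degenerate cases, adapts an idea of Philippon and Waldschmidt \cite{PW}. The new point is to take the degree in the $j$-th variable inversely proportional to $\log E_j$, and to truncate the $j$-th exponential at the same scale. The matrix is then very close to a matrix of at most half its rank, whatever the ratios between the $\log E_j$ may be.

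\section{Two auxiliary results}\label{S:aux}

The following is Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Ph} for a product of copies of $\mathbb G_a$ and of one copy of $\mathbb G_m$, each embedded in $\mathbb P^1$. We have bounded the Hilbert function of the subgroup from below by one of its terms.

\begin{proposition}\label{P:zero}
Let $J$ be a finite set, $g=\sharp J+1$ and $\bG=\C^J\times\C^\times$, with group law written additively. Let $\Sigma\subset\bG$ be a finite set containing the identity, let $v\in\C^J$, and let $U$, $L$ and $k_j$ $(j\in J)$ be positive integers. Let $P$ be a nonzero polynomial of degree $\le k_j$ in $Z_j$ and of degree $\le L$ in $Y$. Assume that $w\mapsto P(z+wv,y)$ vanishes at $0$ to an order $>g(U-1)$ whenever $(z,y)$ is a sum of $g$ elements of $\Sigma$.

Then there is a subgroup $\bG'=W\times T\ne\bG$, where $W$ is a vector subspace of $\C^J$ and $T$ is $\{1\}$ or $\C^\times$, such that
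$$
U^{\epsilon}\cdot\sharp\bigl((\Sigma+\bG')/\bG'\bigr)\prod_{j\in I}k_j\le g!\,L\prod_{j\in J}k_j
$$
for every $I\subset J$ for which the $Z_j$, $j\in I$, are linearly independent on $W$. Here $\epsilon=0$ if $v\in W$, and $\epsilon=1$ otherwise.
\end{proposition}

For $\tau\in\Z_{\ge0}^J$ and $z\in\C^J$ we put $\Delta_\tau(z)=\prod_{j\in J}\binom{z_j}{\tau_j}$. The properties below are classical.

\begin{lemma}\label{L:binom}
Let $k$, $d$, $u_0$ be integers with $d,u_0\ge1$, and assume $\sum\tau_j\le k$.
\\
(a) We have $|\Delta_\tau(z)|\le2^{k+\sum|z_j|}$.
\\
(b) If $dz\in\Z^J$, then $d^{2k}\Delta_\tau(z)\in\Z$.
\\
(c) There is a positive integer $\mathfrak d\le\exp\{2k(1+\log u_0)\}$, depending only on $k$ and $u_0$, such that
$$
\mathfrak d\,\frac{\partial^u}{\partial w^u}\Delta_\tau(z+wv)\Big|_{w=0}\in\Z\qquad(z,v\in\Z^J,\ 0\le u\le u_0).
$$
\end{lemma}

\begin{proof}
For (a) and (b) it is enough to treat one variable, with $\tau\ge1$. We have $|\binom z\tau|\le\binom{\lceil|z|\rceil+\tau-1}{\tau}\le2^{|z|+\tau}$, which gives (a). In (b), the number $\binom z\tau$ is $p$-integral when $p\nmid d$. When $p\mid d$, we use $d^\tau\tau!\binom z\tau\in\Z$ and $v_p(\tau!)\le\tau$.

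In (c), the polynomial $w\mapsto\Delta_\tau(z+wv)$ is integer valued, so it is an integral combination of the $\binom wi$ with $i\le k$. The $u$-th derivative of $\binom wi$ at $0$ is the coefficient of $y^i$ in $(\log(1+y))^u$. This is a sum of terms $\pm1/(i_1\cdots i_u)$ with $i_1+\dots+i_u=i$. After reordering the $i_j$ decreasingly we have $i_j\le k/j$. Thus $\mathfrak d=\prod_{j\le u_0}\operatorname{lcm}(1,\dots,\lfloor k/j\rfloor)$ is a common denominator, and the bound follows from $\operatorname{lcm}(1,\dots,i)\le4^i$.
\end{proof}

\section{Proof of Theorems \ref{Th:I} and \ref{Th:II}}\label{S:proof}

We refer to the two theorems as Case I and Case II. Write $b=(b_1,\dots,b_n)$, and $\alpha^s=\alpha_1^{s_1}\cdots\alpha_n^{s_n}$ for $s\in\Z^n$. If $\alpha^b$ is a root of unity, its order is bounded in terms of $D$, and so is $1/|\Lambda|$. We therefore assume that $\alpha^b$ is not a root of unity.

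We fix an integer $c_0$ which is large in terms of $n$ and $D$. The constants $c_1,c_2,c_3$ depend only on $n$ and $D$, and \emph{not} on $c_0$.

\subsection{Parameters}

We use $m$ linear forms $z_1,\dots,z_m$ on $\C^n$ and an integer $\ell$, defined as follows:
$$
\begin{array}{llll}
\hbox{Case I:}& m=n,& z_j(s)=s_j,& \ell=\lceil c_0\log3\Omega\rceil;\\[3pt]
\hbox{Case II:}& m=n-1,& z_j(s)=s_j-b_js_n/b_n,& \ell=\lceil c_0\log3d\rceil.
\end{array}
$$
In Case II the common kernel of the $z_j$ is $\C b$, and we put $B=d$. In both cases let
$$
\theta=c_0\ell,\qquad L=2\bigl(n(\theta+2)\bigr)^n,\qquad F=(n+1)!\,L,
$$
$$
t_0=2^n(n+1)F,\qquad Q=2t_0L,\qquad R=FQ/\ell .
$$
Next we define
$$
\begin{array}{lll}
\hbox{Case I:}& U=\lfloor R^n\Omega\rfloor+1,& G=2(n+1)\ell U\log B;\\[3pt]
\hbox{Case II:}& U=1,& G=2\ell R^n\Omega'\log A_n .
\end{array}
$$
Since $R\ll_{n,c_0}\ell^{3n-1}$, both theorems will follow from the inequality $|\Lambda|\ge\rme^{-c_0G}$. We assume on the contrary that
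\begin{equation}\label{E:small}
|\Lambda|<\rme^{-c_0G}.
\end{equation}
The ranges and the degrees are
$$
S_j=\frac G{Q\log A_j}\quad(j\le n),\qquad k_j=\Bigl\lfloor\frac G{\ell\log E_j}\Bigr\rfloor=\Bigl\lfloor\frac Q\ell\,\frac{\log A_j}{\log E_j}\,S_j\Bigr\rfloor\quad(j\le m).
$$
We have $\log A_j\le\Omega\log B$ in Case I, and $A_j\le A_n$ in Case II. Also $Q/\ell\ge2^{n+2}$, and $E_j\le B$ in Case I. Hence
\begin{equation}\label{E:sizes}
S_j\ge1,\qquad L\le Q\le G,\qquad k_j\ge2^{n+1}S_j+1,\qquad k_j\ge U .
\end{equation}
In Case I we have $F^n\prod k_j\le R^n\Omega\prod S_j$. In Case II we have $F^n\prod k_j\le FR^{n-1}\Omega'\prod_{j<n}S_j$ and $S_n=2FR^{n-1}\Omega'$. In both cases, therefore,
\begin{equation}\label{E:count}
U\prod_{j=1}^nS_j>F^n\prod_{j=1}^mk_j .
\end{equation}
In Case I we have $U\ll_n\ell^{6n^2}\Omega$, because $c_0\le\ell$, and $\log\Omega\le\ell/c_0$. For $c_0$ large we obtain
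\begin{equation}\label{E:U}
1+\log\bigl((n+1)U\bigr)\le\ell,\qquad u!\,B^u\le\rme^G\quad\bigl(0\le u\le(n+1)(U-1)\bigr),
\end{equation}
the second inequality being a consequence of the first. In Case II these inequalities are trivial.

\subsection{Choice of a subspace}

For $t>0$ let $\Sigma(t)$ be the set of $s\in\Z^n$ with $|s_j|\le tS_j$ for all $j$. Let $V$ be a vector subspace of $\C^n$. A set $I\subset\{1,\dots,m\}$ is called \emph{free on $V$} if the restrictions to $V$ of the $z_j$, $j\in I$, are linearly independent. We put
$$
\nu(V,t)=\sharp(\Sigma(t)\cap V),\qquad \Pi(V)=\max_{I\text{ free on }V}\ \prod_{j\in I}k_j .
$$
The function $\Pi$ is nondecreasing in $V$.

\begin{lemma}\label{L:nob}
If $b\notin V$, then $\nu(V,2^n)\le\Pi(V)$ and $U\,\Pi(V)\le\Pi(V+\C b)$.
\end{lemma}

\begin{proof}
By \eqref{E:sizes}, for $j\le m$ the coordinate $s_j$ takes at most $k_j$ values on $\Sigma(2^n)$.

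In Case I, a point of $V$ is determined by its coordinates indexed by a maximal free set. This gives the first inequality. Any set which is free on $V$ can be enlarged by one index to a set which is free on $V+\C b$. Since $k_j\ge U$, this gives the second.

In Case II the second inequality is trivial. Let $V_0=V\cap\{s_n=0\}$, and let $I$ be a maximal free set on $V_0$. As $z_j=s_j$ on $V_0$, a point of $V$ is determined by $s_n$ and the $s_j$ with $j\in I$. This settles the case $V=V_0$. Otherwise $\dim V=\sharp I+1$. The map $(z_1,\dots,z_m)$ is injective on $V$, because $b\notin V$. Hence $I\cup\{i\}$ is free on $V$ for some $i\notin I$. Since $S_n\le S_i$, the coordinate $s_n$ takes at most $k_i$ values on $\Sigma(2^n)$, and the first inequality follows.
\end{proof}

Consider the subspaces $V$ which contain $b$ and satisfy
\begin{equation}\label{E:star}
U\,\nu(V,2^{n-r})>F^r\,\Pi(V),\qquad r=\dim V .
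\end{equation}
By \eqref{E:count}, the space $\C^n$ is one of them. From now on $V$ is one of least dimension $r$, and $\Sigma_0=\Sigma(2^{n-r})\cap V$.

The span $V_1$ of $\Sigma_0$ contains $b$. Otherwise Lemma \ref{L:nob} would give $U\,\sharp\Sigma_0\le\Pi(V_1+\C b)\le\Pi(V)$, contrary to \eqref{E:star}. So a nonzero multiple of $b$ is an integral combination of elements of $\Sigma_0$. Consequently there is $s^*\in\Sigma_0$ such that $\alpha^{s^*}$ is not a root of unity.

Fix a set $J$, free on $V$, with $\prod_{j\in J}k_j=\Pi(V)$. Since every $k_j$ exceeds $1$, it is a maximal free set. Moreover:
\begin{equation}\label{E:greedy}
\hbox{on $V$, each $z_i$ is a combination of the $z_j$ with $j\in J$ and $k_j\ge k_i$.}
\end{equation}
Indeed, if some $z_j$ with $k_j<k_i$ occurred in the expression of $z_i$, exchanging $j$ for $i$ would increase the product.

For every subspace $V'\subset V$, the maximum $\Pi(V')$ is attained by a subset of $J$. To see this, let $I$ be free on $V'$ and let $i\in I\setminus J$. By \eqref{E:greedy}, we can exchange $i$ for some $j\in J$ with $k_j\ge k_i$ so that the set stays free on $V'$. We repeat this until $I\subset J$.

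We write $z_J=(z_j)_{j\in J}$. This maps $V$ onto $\C^J$.

\subsection{A matrix of maximal rank}

Let $\calM$ be the matrix with entries
\begin{equation}\label{E:entry}
\frac{\partial^u}{\partial w^u}\Delta_\tau\bigl(z_J(s+wb)\bigr)\Big|_{w=0}\cdot\alpha^{ls}.
\end{equation}
Its rows are indexed by the pairs $(s,u)$ with $s\in\Sigma(t_0)\cap V$ and $0\le u\le(n+1)(U-1)$. Its columns are indexed by the pairs $(\tau,l)$ with $0\le\tau_j\le k_j$ for $j\in J$ and $0\le l\le L$. The number $N$ of columns satisfies
\begin{equation}\label{E:N}
L\,\Pi(V)\le N\le(2G)^{n+1}\le\rme^{(n+1)G}.
\end{equation}

\begin{lemma}\label{L:rank}
The matrix $\calM$ has rank $N$.
\end{lemma}

\begin{proof}
Suppose that there is a nontrivial relation between the columns, with coefficients $p_{\tau l}$, and put $P=\sum p_{\tau l}\Delta_\tau(Z)Y^l\ne0$. Let $\Sigma$ be the image of $\Sigma_0\cup\{0,s^*,\dots,Fs^*\}$ under the homomorphism $s\mapsto(z_J(s),\alpha^s)$. A sum of at most $n+1$ elements of $\Sigma$ is the image of a point of $\Sigma(t_0)\cap V$. So Proposition \ref{P:zero} applies with $v=z_J(b)$, and yields a subgroup $\bG'=W\times T$.

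Let $V'=\{s\in V: z_J(s)\in W\}$ and $\sigma=\sharp((\Sigma+\bG')/\bG')$. Since $\Pi(V')$ is attained by a subset of $J$, and $g!\,L\le F$, we have
\begin{equation}\label{E:obstruction}
U^\epsilon\sigma\,\Pi(V')\le F\,\Pi(V),
\end{equation}
where $\epsilon=0$ if $b\in V'$ and $\epsilon=1$ otherwise.

If $V'=V$, then $W=\C^J$, so $T=\{1\}$. The multiples of $s^*$ give $\sigma\ge F+1$, which contradicts \eqref{E:obstruction}.

Hence $r'=\dim V'$ is less than $r$. The set $\Sigma_0$ meets at most $\sigma$ classes modulo $V'$. Taking differences within a class, we find $\sharp\Sigma_0\le\sigma\,\nu(V',2^{n-r'})$. Together with \eqref{E:star} and \eqref{E:obstruction}, this gives
$$
U^{1-\epsilon}\,\nu(V',2^{n-r'})>F^{r-1}\,\Pi(V')\ge F^{r'}\,\Pi(V').
$$
If $b\in V'$, this contradicts the minimality of $r$. If $b\notin V'$, it contradicts Lemma \ref{L:nob}.
\end{proof}

We fix a nonzero $N\times N$ minor $\Theta$ of $\calM$.

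\subsection{The lower bound}

Let $s\in\Sigma(t_0)$ and $\zeta=s+wb$, with $w\in\C$ and $|w|\le1/B$. Then $|z_j(\zeta)|$ is at most $t_0S_j+1$ in Case I, and at most $t_0(S_j+S_n)$ in Case II. Both bounds are at most $2t_0S_j$. Therefore
\begin{equation}\label{E:z}
L|z_j(\zeta)|\le\frac G{\log A_j}\quad(j\le m),\qquad L|s_j|\le\frac G{2\log A_j}\quad(j\le n).
\end{equation}
By Lemma \ref{L:binom}(a) we have $|\Delta_\tau(z_J(\zeta))|\le\rme^{2nG}$. Cauchy's inequality and \eqref{E:U} then bound the first factor of \eqref{E:entry} by $\rme^{(2n+1)G}$.

These first factors are rational numbers with a common denominator $\mathfrak d\le\rme^{2nG}$. To see this, apply Lemma \ref{L:binom} with $k=\sum_{j\in J}k_j\le nG/\ell$. In Case I we use part (c) with $u_0=(n+1)U$, together with \eqref{E:U}. In Case II we have $u=0$, and we use part (b) with $\log d\le\ell$.

Thus $\mathfrak d^N\Theta$ is the value at $(\alpha_1,\dots,\alpha_n)$ of a Laurent polynomial with integer coefficients and of length at most $N!\,\rme^{(4n+1)GN}$. The exponents of its $j$-th variable are at most $NG/(2\log A_j)$ in absolute value. Using \eqref{E:N} we get $\rmh(\mathfrak d^N\Theta)\le(6n+2)GN$, and Liouville's inequality yields
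\begin{equation}\label{E:lower}
|\Theta|\ge\rme^{-c_1GN}.
\end{equation}

\subsection{The upper bound}

Keep $s$, $w$ and $\zeta$ as above, and let $0\le l\le L$. Put $x_j=l\lambda_jz_j(\zeta)$ for $j\le m$. By \eqref{E:hyp} and \eqref{E:z},
$$
|x_j|\le\rme G/E_j\le G .
$$
The difference $\sum_{j\le m}x_j-l\sum_{j\le n}s_j\lambda_j$ is equal to $lw\Lambda$ in Case I, and to $-ls_n\Lambda/b_n$ in Case II. Its modulus is at most $G|\Lambda|$, which is less than $1$ by \eqref{E:small}. Hence
\begin{equation}\label{E:relation}
\Bigl|\alpha^{ls}-\prod_{j\le m}\rme^{x_j}\Bigr|\le2G\,\rme^{(n-c_0)G}.
\end{equation}
We truncate the $j$-th exponential at the order $t_j=\theta k_j$, which satisfies $t_j\ge c_0G/(2\log E_j)$. As $\log E_j\le E_j^{1/2}$ and $c_0\ge2\rme^2$, we have $\rme|x_j|/t_j\le E_j^{-1/2}$. So
\begin{equation}\label{E:taylor}
\Bigl|\rme^{x_j}-\sum_{i<t_j}\frac{x_j^i}{i!}\Bigr|\le\rme^G\Bigl(\frac{\rme|x_j|}{t_j}\Bigr)^{t_j}\le\rme^{G-c_0G/4}.
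\end{equation}
Define the following polynomial functions on $\C^n$:
$$
f_{\tau l}=\Delta_\tau(z_J)\prod_{j\le m}\ \sum_{i<t_j}\frac{(l\lambda_jz_j)^i}{i!}\cdot
$$
Let $\calM'$ be the matrix, indexed like $\calM$, whose entries are $(\partial/\partial w)^uf_{\tau l}(s+wb)$ at $w=0$. Each $\rme^{x_j}$ and each of its truncations has modulus at most $\rme^G$. We combine \eqref{E:relation} and \eqref{E:taylor} with Cauchy's inequality on $|w|=1/B$ and with \eqref{E:U}. We find that the entries of $\calM'$ are bounded by $\rme^{c_2G}$, and those of $\calM-\calM'$ by $\rme^{(c_2-c_0/4)G}$.

We claim that $\calM'$ has rank at most $N/2$. Since $s$ and $b$ lie in $V$, the column $(\tau,l)$ is a linear function of the restriction of $f_{\tau l}$ to $V$. As a polynomial in $z_1,\dots,z_m$, the function $f_{\tau l}$ has degree at most $(\theta+1)k_i$ in $z_i$. By \eqref{E:greedy}, its restriction to $V$ is a polynomial in the $z_j$, $j\in J$, of degree at most $n(\theta+1)k_j$ in $z_j$. Such polynomials form a space of dimension at most
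$$
\bigl(n(\theta+2)\bigr)^n\,\Pi(V)=\tfrac12L\,\Pi(V)\le\tfrac12N,
$$
which proves the claim.

Now write $\calM=\calM'+(\calM-\calM')$ and expand $\Theta$ by multilinearity in the columns. Among the $2^N$ terms, those with more than $N/2$ columns from $\calM'$ vanish. Hence
$$
|\Theta|\le2^NN!\,\rme^{(c_2-c_0/8)GN}\le\rme^{(c_3-c_0/8)GN}.
$$
For $c_0>8(c_1+c_3)$ this contradicts \eqref{E:lower}. So \eqref{E:small} is impossible, and Theorems \ref{Th:I} and \ref{Th:II} are proved. \qed

\section{On the numbers close to a finitely generated group}\label{S:close}

From now on the implied constants are effective, and unless otherwise stated they depend only on $\Gamma$ and $\delta$. The group $\Gamma$ has no torsion; let $g_1,\dots,g_\rho$ be a basis. The height extends to a norm on $\Gamma\otimes\mathbb R$, so the exponents of any $\gamma\in\Gamma$ in this basis are $\ll\rmh(\gamma)$. For the real logarithms $\log g_i$, condition \eqref{E:hyp} holds with $E=\rme$ and $A\ll1$.

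Let $r\in\calN$ have approximant $\gamma$, and put $\xi=r/\gamma$. This number lies in the field generated by $\Gamma$. By Definition \ref{D:close}, condition \eqref{E:hyp} holds for $\log\xi$ with
\begin{equation}\label{E:xi}
\log A=(1+\delta^{-1})(1+\rmh(r)),\qquad \log E=1+\delta\,\rmh(r).
\end{equation}
The ratio $\log A/\log E$ is bounded independently of $r$.

\begin{proof}[Proof of Theorem \ref{Th:LW}]
Write $a_j=\gamma_j\xi_j$ as above. Then $\sum b_j\log a_j$ is a linear form in the $\log\xi_j$ and the $\log g_i$, with integer coefficients $\ll nB\log2A$. We apply Theorem \ref{Th:I} with the parameters \eqref{E:xi}. The product $\Omega$ is bounded in terms of $n$, $\Gamma$ and $\delta$, and each $E_j$ is at most $\rme A$. The result follows.
\end{proof}

Theorems \ref{Th:binomial} and \ref{Th:Pillai} will both come from the next statement.

\begin{proposition}\label{P:roots}
Let $r\in\calN$ have approximant $\gamma$, and let $\eta$ be a positive rational number. Let $d\ge2$ and $0\le p\le d$ be integers, and let
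$$
Z\ge\max\{1,\ \rmh(\eta),\ p(1+\rmh(r))/d\}.
$$
If $r^p\eta^d\ne1$ and $\gamma^p\eta^d\ne1$, then
$$
|\log(r^p\eta^d)|\ge\exp\{-C(\log d)^\kappa Z\},
$$
where $C$ is effectively computable in terms of $\Gamma$ and $\delta$.
\end{proposition}

\begin{proof}
Write $\gamma^p=\prod g_i^{dv_i+w_i}$, with integers $v_i$ and $0\le w_i<d$. Then $v_i\ll Z$. So $\eta_1=\eta\prod g_i^{v_i}$ satisfies $\rmh(\eta_1)+|\log\eta_1|\ll Z$. With $\xi=r/\gamma$, the two linear forms
$$
\Lambda_0=\sum_{i=1}^\rho w_i\log g_i+d\log\eta_1=\log(\gamma^p\eta^d),\qquad \Lambda=\Lambda_0+p\log\xi=\log(r^p\eta^d)
$$
are nonzero. Theorem \ref{Th:II} with $n=\rho+1$ gives $|\Lambda_0|\ge\rme^{-Z_1}$, where
$$
Z+\log d\le Z_1\ll(\log d)^{\kappa/2}Z .
$$
If $d|\log\xi|\le\frac12\rme^{-Z_1}$, then $|\Lambda|\ge\frac12\rme^{-Z_1}$ and we are done.

Otherwise Definition \ref{D:close} gives $\delta\,\rmh(r)\le Z_1+\log(2d/\delta)$, so that $\rmh(r)\ll Z_1$. We can then apply Theorem \ref{Th:II} to $\Lambda$, with $n=\rho+2$, $\alpha_n=\eta_1$ and $\log A_n\ll Z_1$. By \eqref{E:xi} we have $\Omega'\ll1$. Hence $\log|\Lambda|\ge-C'(\log d)^{\kappa/2}Z_1$ with $C'\ll1$.
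\end{proof}

\section{Proof of Theorems \ref{Th:binomial} and \ref{Th:Pillai}}\label{S:applications}

For nonzero real numbers $u$ and $v$, put $M=\max\{|u|,|v|\}$ and $\Lambda=\log|u/v|$. Then
\begin{equation}\label{E:elem}
|u+v|\ge M(1-\rme^{-|\Lambda|})\ge\tfrac12M\min\{1,|\Lambda|\}.
\end{equation}
If $\Lambda=0$ and $u+v\ne0$, then $|u+v|=2M$. We may therefore assume $\Lambda\ne0$ whenever we use \eqref{E:elem}.

\begin{proof}[Proof of Theorem \ref{Th:binomial}]
Let $M=\max\{|ax^d|,|by^d|\}$, so that $M\ge2^d$. We apply Proposition \ref{P:roots} with $r=|a/b|$, $p=1$, $\eta=|x/y|$ and $Z=3(\log M)/d$, and conclude by \eqref{E:elem}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Pillai}]
(a) Let $M=\max\{x^p,y^q\}$ and let $\gamma$ be an approximant of $x$. Write $p=uq+p'$ with $0\le p'<q$, and put $\eta=x^u/y$. Then $\Lambda=\log(x^p/y^q)=\log(x^{p'}\eta^q)$.

If $\gamma^{p'}\eta^q\ne1$, we apply Proposition \ref{P:roots} with $d=q$ and $Z=3(\log M)/q$. It gives $|\Lambda|\ge M^{-3C(\log q)^\kappa/q}$.

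If $\gamma^{p'}\eta^q=1$, then $\Lambda=p'\log\xi$ with $\xi=x/\gamma$. Since $\Lambda\ne0$, we have $p'\ge1$ and $\xi\ne1$. The number $\xi$ has bounded degree and $\rmh(\xi)\ll\log x$. Liouville's inequality gives $|\Lambda|\ge x^{-C'}\ge M^{-C'/p}$ with $C'\ll1$.

In both cases (a) follows from \eqref{E:elem}, as $M^{1/p}\ge2$.

(b) By (a), there is an effective $p_0$ such that $M\le k^2$ for every solution with $\min\{p,q\}\ge p_0$. It remains to treat the solutions in which one exponent has a given value less than $p_0$. The polynomials $X^p-k$ and $X^q+k$ have simple roots. By the theorem of Schinzel and Tijdeman \cite{ScT}, the other exponent is effectively bounded. For each of the finitely many remaining pairs $(p,q)\ne(2,2)$, Baker's theorem on superelliptic equations \cite{Ba} bounds $x$ and $y$. For $p=q=2$ we have $x+y\le|k|$.
\end{proof}

\section{On the integers represented by binomial forms}\label{S:count}

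We use the notation of \cite[\S1]{FW}. For $d\ge3$, let $\calE_d$ be a finite set of pairs of nonzero integers. We assume that $\calE_d$ is nonempty for infinitely many $d$, and that the forms $aX^d+bY^d$ with $(a,b)\in\calE_d$ are pairwise non-isomorphic; the latter amounts to conditions (C1) and (C2) of \cite{FW}. Only representations with $\max\{|x|,|y|\}\ge2$ are counted.

\begin{corollary}\label{Cor:count}
Assume that $\log(1+\sharp\calE_d)=o(d)$. Assume also that for every $(a,b)\in\calE_d$ the number $|a/b|$ lies in $\calN$, with an approximant which is not the $d$-th power of a positive rational number other than $1$.
\\
(a) Every integer $m$ with $|m|\ge2$ has only finitely many representations by the forms of the family.
\\
(b) For $d\ge3$ and $\epsilon>0$, the number of integers in $[-N,N]$ represented by a form of the family of degree $\ge d$ is
$$
\Bigl(\sum_{(a,b)\in\calE_d}C_{a,b}\Bigr)N^{2/d}+O\bigl(N^{\max\{\vartheta_d+\epsilon,\,2/d^\dag\}}\bigr),
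$$
with $C_{a,b}$, $\vartheta_d$ and $d^\dag$ as in \cite{FW}. The implied constant depends on the family, on $d$ and on $\epsilon$.
\end{corollary}

For these families the hypothesis $\max\{|a|,|b|\}\le\exp(\eta d/\log d)$ of \cite[Theorem 1.3]{FW} is thus replaced by the condition on $\sharp\calE_d$ which suffices in the positive definite case.

\begin{proof}
Let $m=ax^d+by^d\ne0$, with $(a,b)\in\calE_d$ and $X=\max\{|x|,|y|\}\ge2$. If $xy=0$ or $|x|=|y|$, then $|m|\ge X^d$. Otherwise Theorem \ref{Th:binomial} applies, and gives $X^d\le m^2$ when $d$ is large. So \cite[Lemma 2.6]{FW} applies with $\theta=2$. It yields (a), the finitely many forms of small degree being covered by Thue's theorem. It also shows that the family is regular in the sense of \cite[Definition 2.1]{FW}, with $A=2$. Then (b) is given by \cite[Theorem 2.5]{FW}.
\end{proof}

\section{What remains of the conjectures}\label{S:conj}

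Let $a$ and $b$ be fixed. The Lang--Waldschmidt conjecture predicts that a nonzero value satisfies $|ax^d+by^d|\ge X^{d-\mu}$ with $\mu$ bounded, while \eqref{E:FW} gives $\mu\ll\log d$. Theorem \ref{Th:I} confirms the prediction as long as $X$ is at most a fixed power of $d$. For all $d$ it gives $\mu\ll(\log\log 9X)^{12}$.

\begin{corollary}\label{Cor:fixed}
Let $a$ and $b$ be nonzero integers. For $d\ge2$, $X=\max\{|x|,|y|\}\ge2$ and $ax^d+by^d\ne0$, we have $|ax^d+by^d|\ge X^{d-\mu}$ with
$$
\mu=C\Bigl(\log\Bigl(3+\frac{\log X}{\log d}\Bigr)\Bigr)^{12},
$$
where $C$ is effectively computable in terms of $a$ and $b$.
\end{corollary}

\begin{proof}
We may assume $xy\ne0$ and $|x|\ne|y|$. Put $\lambda_1=\log|a/b|$, $\lambda_2=\log|x/y|$ and $\Lambda=\lambda_1+d\lambda_2$. By \eqref{E:elem} we may assume $0<|\Lambda|<1$. With $c=2+\log\max\{|a|,|b|\}$ we then have $1/X\le|\lambda_2|\le c/d$. Hence \eqref{E:hyp} holds with
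$$
A_1=\rme^c,\qquad E_1=\rme,\qquad A_2=(\rme X)^c,\qquad E_2=\rme d .
$$
We apply Theorem \ref{Th:I} with $B=\rme d$. Since $\Omega\ll_{a,b}\log X/\log d$, the result follows from \eqref{E:elem}.
\end{proof}

We have not proved either conjecture in general. When the $\alpha_j$ are not close to $1$ or to a fixed group, our estimates do not improve on the product of the heights. In particular Pillai's conjecture stays open for unrestricted $x$. Moreover the exponent in Theorem \ref{Th:LW} depends on $n$, $\Gamma$ and $\delta$, whereas \cite[Conjecture 7.1]{FW} asks for an absolute exponent on each $\rmH(a_j)$ and each $|b_j|$.

\begin{thebibliography}{ScT}

\bibitem[Ba]{Ba} A.~Baker, \emph{Bounds for the solutions of the hyperelliptic equation}, Proc. Cambridge Philos. Soc. 65 (1969), 439--444.

\bibitem[BW]{BW} A.~Baker and G.~W\"ustholz, \emph{Logarithmic forms and group varieties}, J. Reine Angew. Math. 442 (1993), 19--62.

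\bibitem[Bu1]{Bu1} Y.~Bugeaud, \emph{Effective irrationality measures for quotients of logarithms of rational numbers}, Hardy--Ramanujan J. 38 (2015), 45--48.

\bibitem[Bu2]{Bu2} Y.~Bugeaud, \emph{Effective irrationality measures for real and $p$-adic roots of rational numbers close to $1$, with an application to parametric families of Thue--Mahler equations}, arXiv:1602.05463.

\bibitem[Ch]{Ch} G.~V.~Chudnovsky, \emph{Linear forms in logarithms of rational numbers: an ineffective measure with the best possible exponent}, arXiv:2611.30820.

\bibitem[FW]{FW} \'E.~Fouvry and M.~Waldschmidt, \emph{Number of integers represented by families of binary forms II: binomial forms}, arXiv:2306.02462 (version of June 2023).

\bibitem[HK]{HK} N.~Hirata-Kohno, \emph{Formes lin\'eaires de logarithmes de points alg\'ebriques sur les groupes alg\'ebriques}, Invent. Math. 104 (1991), 401--433.

\bibitem[La]{La} S.~Lang, \emph{Elliptic Curves: Diophantine Analysis}, Grundlehren Math. Wiss. 231, Springer, 1978.

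\bibitem[Lau]{Lau} M.~Laurent, \emph{Linear forms in two logarithms and interpolation determinants}, Acta Arith. 66 (1994), 181--199.

\bibitem[Ma]{Ma} E.~M.~Matveev, \emph{An explicit lower bound for a homogeneous rational linear form in logarithms of algebraic numbers II}, Izv. Math. 64 (2000), 1217--1269.

\bibitem[Ph]{Ph} P.~Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986), 355--383; errata et addenda, 115 (1987), 397--398.

\bibitem[PW]{PW} P.~Philippon and M.~Waldschmidt, \emph{Formes lin\'eaires de logarithmes sur les groupes alg\'ebriques commutatifs}, Illinois J. Math. 32 (1988), 281--314.

\bibitem[ScT]{ScT} A.~Schinzel and R.~Tijdeman, \emph{On the equation $y^m=P(x)$}, Acta Arith. 31 (1976), 199--204.

\bibitem[Sh]{Sh} T.~N.~Shorey, \emph{Linear forms in the logarithms of algebraic numbers with small coefficients I}, J. Indian Math. Soc. 38 (1974), 271--284.

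\bibitem[ST]{ST} T.~N.~Shorey and R.~Tijdeman, \emph{Exponential Diophantine Equations}, Cambridge Tracts in Math. 87, Cambridge Univ. Press, 1986.

\bibitem[W1]{W1} M.~Waldschmidt, \emph{Nouvelles m\'ethodes pour minorer des combinaisons lin\'eaires de logarithmes de nombres alg\'ebriques}, S\'em. Th\'eor. Nombres Bordeaux (2) 3 (1991), 129--185.

\bibitem[W2]{W2} M.~Waldschmidt, \emph{Diophantine Approximation on Linear Algebraic Groups}, Grundlehren Math. Wiss. 326, Springer, 2000.

\bibitem[W3]{W3} M.~Waldschmidt, \emph{Perfect powers: Pillai's works and their developments}, arXiv:0908.4031.

\end{thebibliography}

\end{document}
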